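# Anderson localization at all but one value of the average gap in a two-dimensional random gap model

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider two-dimensional Dirac fermions with a random gap, discretized on a square lattice with Kac–Ward hopping. The gaps are independent, with an arbitrary common distribution on a compact subset of $(-\sqrt2,\infty)$ in units of the hopping. We prove that the averaged two-particle Green's function at the Dirac point decays exponentially for every value of the average gap except at most one. There is no approximation, and scattering need not be strong. At the exceptional value the Chern number jumps and localization fails. The model therefore has no metallic phase.

## 1 Introduction

Disorder tends to trap a quantum particle in two dimensions [2]. For the scalar Anderson model with a box distribution, a recent preprint obtains pure point spectrum at every disorder strength [3]. A Dirac particle is different. The two signs of its gap give insulators with different Chern numbers, so localization must fail somewhere between them. The question is whether it fails on an interval, as in a metal, or at a single point.

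Hill and Ziegler [1] studied this problem through the averaged product $K$ of two Green's functions. They replaced $K$ by a saddle-point approximation and derived exponential decay when the scattering rate $\eta$ exceeds $4$. For weak scattering they concluded that the system is metallic.

Rigorous results for such Hamiltonians cover large disorder [4] and the vicinity of band edges [5, 6]. A jump of the Chern number is known to force delocalization somewhere in the remaining region [6, 7]. These results do not determine the size of the delocalized set. That it is a single point is suggested by the relation between random gaps and random Ising bonds [8], by a field-theoretic argument of Read and Ludwig [9], and by simulations [10]. The closest exact analogue concerns unitary networks of another symmetry class, which map to percolation [11].

Here we prove the single-point scenario for a lattice version of the random gap model. We treat $K$ itself and remove the condition of strong scattering. The continuum limit and the random term are those of Ref. [1], but the kinetic term is discretized differently. This choice lets us bound the Green's function by connection probabilities of a random-cluster model with quenched random bonds.

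The main task is then to show that this disordered cluster model has a sharp transition. Sharpness is known without disorder [12, 13]. With disorder, self-dual points are known to be critical [14], the case where all bonds lie on one side of the critical value is understood [15], and critical interfaces have recently been identified for weak disorder [16]. We know of no proof of sharpness at arbitrary disorder strength, and we give one in Sect. 3.

## 2 Model

At the Dirac point, one block of the Hamiltonian of Ref. [1] reads, in suitable coordinates,
$$h=v_F(k_1\sigma_1+k_2\sigma_2)+m\sigma_3+O(k^2). \tag{1}$$

Let $\mathbb L$ be the set of midpoints of the edges of $\mathbb Z^2$. It is a rotated square lattice, and we identify each site $x\in\mathbb L$ with its edge. The two spinor components at $x$ are labelled by the two orientations $a,\bar a$ of this edge. Let $\rho a$ be the oriented edge obtained by rotating $a$ by $\pi/2$ about its tail. On $\ell^2(\mathbb L;\mathbb C^2)$ we define
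$$(h\psi)(a)=M_x\,\psi(\bar a)-\sum_{l=1}^3e^{i\pi(l-2)/4}\,\psi(\rho^la),\qquad M_x=1+\sqrt2+m_x. \tag{2}$$
This is a Hermitean form of the Kac–Ward matrix [17]. In the basis $a\pm\bar a$ the first term is $M_x\sigma_3$, so the disorder is the on-site gap $m_x\sigma_3$. The hopping term has norm $1+\sqrt2$. Without disorder there is exactly one Dirac node, near which Eq. (2) reduces to Eq. (1) (cf. Appendix A).

We assume $m_x>-\sqrt2$ and write $M_x=1+\sqrt2\,e^{u_x}$, so that $u_x$ and $m_x$ have the same sign. The gaps are given by
$$u_x=U(\mu,\xi_x).$$
Here the $\xi_x\in[-\frac12,\frac12]$ are i.i.d. with an arbitrary law, and $\mu$ ranges over an open interval $I$. The function $U$ is continuous, and strictly increasing in $\mu$. Two examples are
$$m_x=\mu+W\xi_x,\qquad I=(W/2-\sqrt2,\infty), \tag{3}$$
$$u_x=\mu+W\xi_x,\qquad I=\mathbb R. \tag{4}$$
For uniform $\xi_x$, Eq. (3) is the box distribution of Ref. [1] with average gap $\mu$.

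The disorder average is $\langle\cdots\rangle$. Distances are measured in the maximum norm, in which the hopping has range $1$. We put $B_L(x)=\{y\in\mathbb L:|y-x|\le L\}$. For $\Lambda\subset\mathbb L$, $1_\Lambda$ is the projection on $\Lambda$ and $h_\Lambda$ is the restriction of $h$. Positive constants $c,C$ may change from line to line. They never depend on sites, length scales or the parameter $\epsilon$ below.

### 2.1 Transition probability

Let $G(z)=(h-z)^{-1}$. As in Ref. [1], transport at the Dirac point is described by
$$K_{xy}(\epsilon)=\langle{\rm Tr}\,G_{xy}(i\epsilon)G_{yx}(-i\epsilon)\rangle,\qquad \sigma(\epsilon)=\epsilon^2\sum_y(y_1-x_1)^2K_{xy}(\epsilon).$$
Localization means exponential decay of $K$, and the DC conductivity is proportional to $\lim_{\epsilon\to0}\sigma(\epsilon)$.

**Theorem.** *There is $\mu_c\in[\inf I,\sup I]$ with the following properties.*

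*(i) For every $\mu\in I\setminus\{\mu_c\}$ there are $c,C>0$ such that*
$$K_{xy}(\epsilon)\le Ce^{-c|x-y|}\qquad\text{for all }x,y\in\mathbb L,\ \epsilon>0. \tag{5}$$
*In particular, $\sigma(\epsilon)=O(\epsilon^2)$.*

*(ii) The Chern number of the states of negative energy is $0$ for $\mu>\mu_c$ and has modulus $1$ for $\mu<\mu_c$.*

*(iii) If $\mu_c\in I$, then Eq. (5) fails at $\mu_c$. More precisely, for all integers $L\ge2$,*
$$\sup_{\epsilon>0}\ \max_{L-1\le|x-y|\le L+1}K_{xy}(\epsilon)\ge cL^{-16}.$$

*(iv) For the family (4) with symmetric $\xi_x$, we have $\mu_c=0$ for every $W\ge0$. For the family (3) with $W<\sqrt2$, we have $\mu_c\in[-W/2,W/2]\subset I$.*

The decay in (i) is in general not due to a spectral gap. If $0$ is in the support of the law of $m_x$, there are almost surely arbitrarily large regions with $m_x\approx0$, and $E=0$ belongs to the spectrum.

### 2.2 Random clusters

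A configuration $\omega$ declares each edge of a finite graph open ($\omega_x=1$) or closed ($\omega_x=0$). The random-cluster measure is
$$\phi(\omega)\propto2^{k(\omega)}\prod_{x\ \rm open}w_x,\qquad w_x=\frac2{M_x-1}=\sqrt2\,e^{-u_x}, \tag{6}$$
where $k(\omega)$ is the number of clusters. We write $\phi^0$ and $\phi^1$ for free and wired boundary conditions. We use the following standard facts [18].

- The measure, also after conditioning on the states of some edges, satisfies the FKG inequality. It is stochastically increasing in these states and in each $w_x$.
- Conditionally on the edges outside a subgraph, it lies between the free and wired measures of that subgraph.
- The conditional probability that an edge is open lies between $w_x/(w_x+2)$ and $w_x/(w_x+1)$.
- A dual edge is called open when the edge it crosses is closed. Planar duality exchanges free and wired conditions and sends $u_x$ to $-u_x$.
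- The connection probability $\phi(v\leftrightarrow v')$ is the two-point function of a ferromagnetic Ising model.

For a vertex $v$ let $Q_R(v)=v+[-R,R]^2$, with $Q_R=Q_R(0)$, and put
$$\theta_R(v)=\phi^1_{Q_R(v)}\big(v\leftrightarrow\partial Q_R(v)\big).$$
Let $\Theta_R(x)$ be the maximum of $\theta_R$ over the two endpoints of the edge $x$. Define $\Theta^*_R(x)$ in the same way on the dual lattice. We consider two conditions on the gaps:
$$({\rm D})\quad\langle\Theta_R(x)\rangle\le Ce^{-cR},\qquad\qquad({\rm D}^*)\quad\langle\Theta^*_R(x)\rangle\le Ce^{-cR}.$$
Increasing the $u_x$ preserves (D), and decreasing them preserves (D\*). Condition (D\*) for $u$ is condition (D) for $-u$.

The link with the Hamiltonian is deterministic. It is derived in Appendix B.

**Lemma 1.** *Let $M_x\ge M_->1$ for all $x$. For every finite $\Lambda$ the matrix $h_\Lambda$ is invertible, and $\|(h_\Lambda^{-1})_{xy}\|\le C$. If $1\le R\le|x-y|-2$ and $B_{R+1}(x)\subset\Lambda$, then*
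$$\|(h_\Lambda^{-1})_{xy}\|\le C\min\{\Theta_R(x),\Theta^*_R(x)\}. \tag{7}$$
*The constant depends only on $M_-$.*

## 3 Probabilistic Results: sharpness of the cluster transition

**Proposition 2.** *Let the $u_x$ be bounded and i.i.d., and let $s>0$. Then $u+2s$ satisfies* (D) *or $u-2s$ satisfies* (D\*).

We follow the strategy of Duminil-Copin, Raoufi and Tassion for the model without disorder [13], including their averaging over nested rectangles. The obstacle is that the disorder-averaged measure has no domain Markov property. We deal with it in two ways. The influence inequality is extended to the joint randomness of gaps and clusters, and the boundary conditions are changed at fixed disorder.

Fix a large integer $r$. Let $\phi_t$ be the measure (6) for the variables $u_x+t$ on the torus of side $100r^2$, and let $P_t=\langle\phi_t\rangle$. We extend configurations periodically to $\mathbb Z^2$. Then $P_t$ has all the symmetries of $\mathbb Z^2$. It is also positively associated, by the FKG inequality for $\phi_t$ followed by Harris' inequality for the independent $u_x$.

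A $(2r+1)\times2r$ rectangle has either an open crossing from left to right or a dual crossing from top to bottom. Hence a square of side $2r$ is crossed with $P_0$-probability at least $1/2$ by open edges, or with probability at least $1/2$ by dual edges. One of these alternatives holds for infinitely many $r$.

We treat the dual alternative and prove (D) for $u+2s$ in three steps. The argument uses only the following properties of $\phi_t$: the lattice symmetries, the first three facts listed in Sect. 2.2, and the dependence on $u_x+t$ through the factor $e^{-(u_x+t)\omega_x}$. The dual configuration has the same properties with $u+t$ replaced by $-u-t$. In the other alternative the same argument therefore gives (D\*) for $u-2s$.

**Step 1: crossings become very likely.** For $0\le j\le r$ let $A_j$ be the event that the rectangle
$$[-6r-j,\,6r+j]\times[-2r+j,\,2r-j],$$
centered at a dual vertex, has a horizontal dual crossing. These events are decreasing in $\omega$, and $A_{j+1}\subset A_j$. Put $f_j(t)=P_t(A_j)$ for $0\le t\le s$.

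Köhler-Schindler and Tassion [19, Theorem 1] prove that there is an increasing homeomorphism $\psi$ of $[0,1]$ with the following property. For every symmetric, positively associated bond percolation on $\mathbb Z^2$, a $14r\times2r$ rectangle is crossed the long way with probability at least $\psi(p)$, where $p$ is the probability of crossing it the short way. Consequently
$$f_j(t)\ge f_r(0)\ge\psi(1/2)>0. \tag{8}$$

For a decreasing event $A$ define $I_x(A)=-\langle{\rm Cov}_{\phi_t}(1_A,\omega_x)\rangle\ge0$. Differentiation and Appendix C give
$$\frac{dP_t(A)}{dt}=\sum_xI_x(A)\ge c\,P_t(A)\big(1-P_t(A)\big)\log\frac c{\max_xI_x(A)}. \tag{9}$$

Let $k=\lfloor\sqrt r\rfloor$ and $k\le j\le r-k$. For $z\in\mathbb Z^2$ with $|z|\le k$, the translated event satisfies $A_{j+k}\subset A_j+z\subset A_{j-k}$. It thus differs from $A_j$ on a set of probability at most $d_j=f_{j-k}-f_{j+k}$. By translation invariance,
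$$I_x(A_j)=I_{x+z}(A_j+z)\le I_{x+z}(A_j)+d_j.$$
Averaging over the at least $r$ values of $z$ gives
$$\max_xI_x(A_j)\le f_j'/r+d_j.$$

By telescoping, $\sum_jd_j\le2k$. So for each $t$, all but at most $4r^{3/4}$ of the indices $0\le j\le r$ satisfy both $k\le j\le r-k$ and $d_j\le r^{-1/4}$. For such an index, either $f_j'\ge r^{3/4}$ or $\max_xI_x(A_j)\le2r^{-1/4}$. In both cases Eqs. (8) and (9) give $f_j'\ge c(1-f_j)\log r$ for large $r$.

The remaining indices have $f_j'\ge0$. The mean $\bar f$ of $f_0,\dots,f_r$ therefore obeys
$$\bar f'\ge c\,(1-\bar f-4r^{-1/4})\log r.$$
We integrate from $0$ to $s$ and use $f_0\ge\bar f$. With $\alpha=\min(cs,1/4)$ this yields
$$1-P_s(A_0)\le5r^{-\alpha}. \tag{10}$$

**Step 2: a much smaller probability at fixed disorder.** Put $N=\lfloor r^{\alpha/4}\rfloor$ and $n=Nr$. Four translated and rotated copies of $A_0$ produce a dual circuit in $Q_{7r}(z)$ that surrounds $Q_r(z)$. Let $\mathcal G$ be the event that such a circuit exists for every $z\in r\mathbb Z^2\cap Q_{2n}$. By Eq. (10) and a union bound,
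$$1-P_s(\mathcal G)\le CN^2r^{-\alpha}\le Cr^{-\alpha/2}.$$
Call the disorder *good* if $\phi_s(\mathcal G)\ge1/2$. By Markov's inequality it is good with probability at least $1-Cr^{-\alpha/2}$.

Let $H(\omega)$ be the least number of closed edges on a path from $Q_n$ to $\partial Q_{2n}$. Such a path visits vertices $v_i$ with $|v_i|=n+20ri$ for $1\le i\le N/20-1$. On $\mathcal G$, each $v_i$ is surrounded by a dual circuit lying within distance $8r$ of it. These circuits are disjoint, and the path crosses each of them. For good disorder and large $r$ we conclude that $\phi_s(H)\ge N/60$.

We now use the argument of Grimmett and Piza [22]. Let $D=\{H=0\}$ and $|\omega|=\sum_x\omega_x$. Both $1_D$ and $|\omega|+H$ are increasing, so the FKG inequality gives
$$-\frac{d\phi_t(D)}{dt}={\rm Cov}_{\phi_t}(1_D,|\omega|)\ge-{\rm Cov}_{\phi_t}(1_D,H)=\phi_t(D)\,\phi_t(H).$$
Since $\phi_t(H)$ increases with $t$, good disorder satisfies
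$$\phi_{2s}(Q_n\leftrightarrow\partial Q_{2n})\le e^{-sN/60}. \tag{11}$$

**Step 3: wired boundary conditions.** All measures now refer to $u+2s$. Lieb's inequality [23] states the following for any Ising ferromagnet with pair couplings. If a set $S$ separates the spin $v$ from the spin $v''$, their correlation is at most the sum over $v'\in S$ of the correlation of $v$ with $v'$, computed without the couplings beyond $S$, times the full correlation of $v'$ with $v''$.

We take $S=\partial Q_{2n}$ and let $v''$ be the wired boundary of $Q_{3n}$. For $v\in Q_n$ we obtain
$$\phi^1_{Q_{3n}}(v\leftrightarrow\partial Q_{3n})\le\sum_{v'\in\partial Q_{2n}}\phi^0_{Q_{2n}}(v\leftrightarrow v')\le16n\,\phi_{2s}(Q_n\leftrightarrow\partial Q_{2n}).$$
Summing over $v$ and using Eq. (11) gives
$$p_n:=\big\langle\phi^1_{Q_{3n}}(Q_n\leftrightarrow\partial Q_{3n})\big\rangle\le Cr^{-\alpha/2}+Cn^3e^{-sN/60}.$$
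The right-hand side tends to zero along our sequence of $r$. Fix $n$ with $8p_n^{1/16}\le1/2$.

Call $z\in2n\mathbb Z^2$ *occupied* if $Q_n(z)\leftrightarrow\partial Q_{3n}(z)$. An open path from $0$ to $\partial Q_R$ yields a self-avoiding chain of $\ell=\lfloor R/2n\rfloor-2$ occupied points. The chain starts at $0$, has steps of length $2n$, and its boxes $Q_{3n}(z)$ lie in $Q_R$. There are at most $8^\ell$ possible chains.

Each chain contains at least $\ell/16$ points that are congruent modulo $8n$, and their boxes are disjoint. By successive conditioning, the probability that all these points are occupied is at most the product of the wired probabilities in their boxes. The factors depend on disjoint sets of gaps, so they are independent. Hence
$$\langle\theta_R(0)\rangle\le(8p_n^{1/16})^\ell\le2^{-\ell},$$
which is (D). ∎

## 4 Analytic Results: decay of the Green's function

Lemma 1 concerns $\epsilon=0$, whereas Eq. (5) must hold uniformly in $\epsilon$. We bridge this with a multiscale argument in the spirit of Ref. [24]. Write $G_\Lambda=(h_\Lambda-i\epsilon)^{-1}$ for real $\epsilon\ne0$, and $G=G_{\mathbb L}$. Lemma 1 implies
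$$\|G_\Lambda\|\le\|h_\Lambda^{-1}\|\le C|\Lambda| \tag{12}$$
for every realization of the gaps. This replaces the usual probabilistic estimate of resonances, which is why the law of the gaps needs no density.

### 4.1 Finite-size criterion

Let $\partial B_L(x)=B_L(x)\setminus B_{L-1}(x)$ and define
$$X_L(x)=\|1_xG_{B_L(x)}1_{\partial B_L(x)}\|,\qquad\beta(L)=\sup_{\epsilon\ne0}\max_x\langle X_L(x)\rangle.$$
For $B\subset\Lambda$, extend $G_B$ by zero and put $\Gamma=1_Bh1_{\Lambda\setminus B}$. The resolvent identities are
$$1_BG_\Lambda=G_B-G_B\Gamma G_\Lambda,\qquad G_\Lambda1_B=G_B-G_\Lambda\Gamma^\dagger G_B. \tag{13}$$

Suppose that $|x-y|\ge2L+2$ and that $\Lambda$ contains $B_L(x)$ and $B_L(y)$. No hopping connects these two boxes. Using the first identity at $x$ and the second at $y$, we get
$$\|(G_\Lambda)_{xy}\|\le C\|G_\Lambda\|\,X_L(x)X_L(y), \tag{14}$$
where $X_L(y)$ is evaluated at $-\epsilon$. The two factors $X_L$ are independent.

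For any $\Lambda\supset B_R(x)$, the second identity and Eq. (12) give
$$X_R(x)\le CR^2\sum_{y:\ R-1\le|y-x|\le R+1}\|(G_\Lambda)_{xy}\|. \tag{15}$$
The sum has $O(R)$ terms.

Take $2L+3\le R\le4L+9$ and $\Lambda=B_{2R}(x)$. Eqs. (12), (14) and (15) yield $\beta(R)\le C_0L^5\beta(L)^2$, where $C_0\ge1$ depends only on $M_-$. Since $R\le13L$, the quantity $b(L)=13^5C_0L^5\beta(L)$ satisfies $b(R)\le b(L)^2$. Our criterion is
$$b(L_0)<1/e\qquad\text{for some integer }L_0\ge1. \tag{16}$$

Assume (16) and put $L_{k+1}=2L_k+3$. Then $b(L_k)\le e^{-2^k}$ and $L_k+3=2^k(L_0+3)$. For $L_{k+1}\le R<L_{k+2}$ we have $\beta(R)\le b(L_k)^2$, and therefore
$$\beta(R)\le e^{-R/(2L_0+6)}\qquad(R\ge2L_0+3). \tag{17}$$

The criterion is stable. By Eq. (12), changing all gaps by at most a small $\delta$ changes $X_{L_0}$ by at most $CL_0^4\delta$, uniformly in $\epsilon$.

### 4.2 Exponential decay

Assume (D). The case (D\*) is identical, with $\Theta^*$ in place of $\Theta$.

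For each realization, let $g$ be an entrywise subsequential limit of $h_\Lambda^{-1}$ as $\Lambda\uparrow\mathbb L$. This matrix is Hermitean and obeys the bounds of Lemma 1. Since $h$ has finite range, $gh=hg=1$ entrywise.

We first verify (16). Put $B_j=B_j(x)$ and $\ell=\lfloor L^{1/4}\rfloor$. Outside an event of probability at most $CL^4e^{-c\ell}$, we have $\Theta_\ell(y)\le L^{-2}$ for all $y\in B_L$. The row and column sums of $1_{B_L}g1_{B_L}$ are then at most $C\sqrt L$. Every $\varphi$ supported in $B_{L-1}$ satisfies $\varphi=1_{B_L}g1_{B_L}h\varphi$, so
$$\|\varphi\|\le C\sqrt L\,\|h\varphi\|\le C\sqrt L\,\|(h-i\epsilon)\varphi\|. \tag{18}$$

Let $\psi=G_{B_L}\varphi_0$, where $\varphi_0$ is a unit vector supported on $\partial B_L$. Then $(h-i\epsilon)\psi=0$ on $B_{L-1}$. For $j+d\le L-1$, choose a cutoff $\chi$ that equals $1$ on $B_j$, vanishes outside $B_{j+d}$, and has Lipschitz constant $1/d$. Since $(h-i\epsilon)\chi\psi=[h,\chi]\psi$, Eq. (18) gives
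$$\|1_{B_j}\psi\|\le\frac{C\sqrt L}d\,\|1_{B_{j+d+1}}\psi\|.$$
Choose $d$ of order $\sqrt L$ so that the prefactor is at most $1/2$. Iterating from $j=0$ and using Eq. (12), we get $X_L(x)\le CL^2e^{-c\sqrt L}$.

On the exceptional event we still have $X_L(x)\le CL^2$. Hence $\beta(L)\le CL^6e^{-cL^{1/4}}$, and (16) holds for large $L_0$.

We now pass to the infinite lattice. Since $G1_y=Gh\,g1_y$ and $\|Gh\|\le1$,
$$\|G1_y\|^2\le\sum_z\|g_{zy}\|^2\le C\Big(1+\sum_{R\ge1}R\,\Theta_R(y)\Big).$$
By (D), $\Theta_R\le1$ and Minkowski's inequality, the right-hand side has finite moments of all orders. In particular $g1_y$ is almost surely square summable, which justifies the identity just used. This bound also settles Eq. (5) for $|x-y|\le1$.

For $|x-y|>1$ take $L=\lceil|x-y|\rceil-1$. Eq. (13) gives
$$\|G_{xy}\|\le CX_L(x)\,\|G1_y\|. \tag{19}$$
By the Cauchy–Schwarz inequality and $X_L\le CL^2$,
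$$K_{xy}(\epsilon)\le2\langle\|G_{xy}\|^2\rangle\le CL^3\beta(L)^{1/2}.$$
Together with Eq. (17), this proves Eq. (5) under either (D) or (D\*).

### 4.3 Chern number

We show that (16) alone makes the Chern number well defined and locally constant. This use of a topological invariant follows Ref. [7].

Let $\nu$ be the density-of-states measure per unit cell. Cutting $\mathbb L$ into boxes of side $L$ is a perturbation of rank $O(L)$ per box. By Eq. (12) it leaves no eigenvalue in $|E|<cL^{-2}$. Hence $\nu([-\lambda,\lambda])\le C\sqrt\lambda$. It follows that $0$ is almost surely not an eigenvalue, and that
$$\langle\|G1_y\|^2\rangle\le\int\frac{d\nu(E)}{E^2+\epsilon^2}\le C|\epsilon|^{-3/2}.$$

Under (16), Eqs. (17) and (19) then give $\langle\|G_{xy}\|\rangle\le Ce^{-c|x-y|}|\epsilon|^{-3/4}$. For $x\ne y$ we also have $\|G_{xy}\|\le\|h\|\epsilon^{-2}$. The projection $\Pi$ on negative energies has the off-diagonal elements
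$$\Pi_{xy}=-\frac1{2\pi}\int_{-\infty}^\infty G_{xy}(i\epsilon)\,d\epsilon.$$
We use the first bound for $|\epsilon|\le1$ and the geometric mean of the two bounds for $|\epsilon|>1$. This gives $\langle\|\Pi_{xy}\|\rangle\le Ce^{-c|x-y|}$.

Bellissard, van Elst and Schulz-Baldes [25] show that, for an ergodic projection with $\sum_y|x-y|^2\langle\|\Pi_{xy}\|^2\rangle<\infty$, the Chern number
$$\mathcal C=2\pi i\,\big\langle{\rm Tr}\,1_{\rm cell}\,\Pi\,[[x_1,\Pi],[x_2,\Pi]]\big\rangle$$
is an integer. Here $x_1,x_2$ are the coordinates of the unit cells.

Under a small uniform change of the gaps, (16) persists, so the decay of $\Pi_{xy}$ is locally uniform. Each $\Pi_{xy}$ is almost surely continuous under this change, because $0$ is not an eigenvalue. By dominated convergence $\mathcal C$ is continuous, and hence locally constant.

If (D) holds, we raise all $u_x$ linearly to a common positive value. Condition (D) holds along the way, so Appendix A gives $\mathcal C=0$. If (D\*) holds, we lower them to a common negative value and obtain $|\mathcal C|=1$. In particular, (D) and (D\*) exclude each other.

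### 4.4 Proof of the Theorem

Let $\mu_c$ be the infimum of the $\mu\in I$ that satisfy (D), and put $\mu_c=\sup I$ if there are none. By monotonicity, (D) holds for $\mu>\mu_c$.

For $\mu<\mu_c$ choose $\mu'\in(\mu,\mu_c)$ and put
$$4s=\min_\xi\,[U(\mu',\xi)-U(\mu,\xi)]>0.$$
Apply Proposition 2 to the variables $U(\mu,\xi_x)+2s$. Its first alternative would imply (D) at $\mu'$, which is false. So (D\*) holds at $\mu$. Sects. 4.2 and 4.3 now give (i) and (ii).

If $\mu_c\in I$, the Chern number is not locally constant there. Thus (16) fails, and $\beta(L)\ge cL^{-5}$ for every $L$. Eq. (15) with $\Lambda=\mathbb L$ then gives $\langle\|G_{xy}\|\rangle\ge cL^{-8}$ for some $\epsilon\ne0$ and some $x,y$ with $L-1\le|x-y|\le L+1$. Jensen's inequality and $K_{xy}(-\epsilon)=K_{yx}(\epsilon)$ yield (iii).

For symmetric $\xi_x$, the two alternatives of Proposition 2 for $u=W\xi$ are equivalent. Both therefore hold for every $s>0$, and $\mu_c=0$ in the family (4).

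The case $W=0$ shows that a constant positive gap satisfies (D) and a constant negative gap satisfies (D\*). By monotonicity, the family (3) satisfies (D) for $\mu>W/2$ and (D\*) for $\mu<-W/2$. The second range meets $I$ when $W<\sqrt2$. This proves (iv). ∎

## 5 Discussion and conclusion

The exponential decay obtained in Ref. [1] for an approximation of $K$ at $\eta>4$ holds in the model (2) for the exact $K$, at weak and strong disorder alike. By (iii), the exceptional value cannot be removed. The mechanism is visible in Eq. (7): propagation over a long distance needs both a long open path and a long dual path. Proposition 2 shows that one of them is exponentially unlikely unless $\mu=\mu_c$.

The result has three limitations.

- The proof needs the Kac–Ward hopping and $m_x>-\sqrt2$, which make the weights (6) positive. It does not cover the discretization used for the transfer-matrix calculation of Ref. [1], so it does not determine the critical width found there. Some restriction is expected, since simulations of other lattice and network models do find a metal [28].
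- It concerns the Dirac point. We do not prove pure point spectrum in a surrounding energy interval.
- It gives no useful estimate of the localization length near $\mu_c$, and the exponent in (iii) is not optimized.

Within this setting the phase diagram at the Dirac point is complete. Two insulators with different Chern numbers are separated by a single delocalized point, with no metallic interval between them. For symmetric disorder in the family (4), this point is $\mu=0$ at every disorder strength.

## Appendix A: Lattice Hamiltonian without disorder

Let $e_0,\dots,e_3$ be the lattice directions in counterclockwise order. For an oriented edge $a$ with tail $v$ and direction $e_j$, put $\psi(a)=e^{ik\cdot v}\psi_j$. For constant $M$, Eq. (2) becomes
$$(h(k)\psi)_j=Me^{ik\cdot e_j}\psi_{j+2}-e^{-i\pi/4}\psi_{j+1}-\psi_{j+2}-e^{i\pi/4}\psi_{j+3}.$$
Its determinant is
$$\det h(k)=(M^2-2M-1)^2+2M(M^2-1)(2-\cos k_1-\cos k_2).$$
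For $M>1$ this vanishes only at $M=1+\sqrt2$ and $k=0$.

At $k=0$ the eigenvectors are $\psi^{(n)}_j=i^{nj}/2$ for $n=0,1,2,3$. Their eigenvalues are $m$, $-m-2\sqrt2$, $m+2\sqrt2$ and $-m$. On the span of $\psi^{(0)}$ and $\psi^{(3)}$, the term linear in $k$ has zero diagonal and the off-diagonal element $-\frac{iM}2(k_1-ik_2)$. After a change of phase this is Eq. (1), with $v_F=(1+\sqrt2)/2$ at the node.

For $m>0$, $M$ exceeds the norm of the hopping term. The hopping can then be switched off without closing the gap, so $\mathcal C=0$. At $m=0$ the gap of a single Dirac cone changes sign, so $|\mathcal C|=1$ for $-\sqrt2<m<0$.

## Appendix B: Cluster representation of the Green's function

Lemma 1 is a version of the known relation between the inverse Kac–Ward matrix and Smirnov's fermionic observables [17, 26]. We derive the form needed here. We may assume that $\Lambda$ is a connected graph, since $h_\Lambda$ is a direct sum over components.

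Put $\tau_x=1/M_x$ and $\tau(F)=\prod_{x\in F}\tau_x$. Let $Z=\sum_F\tau(F)$, summed over the subgraphs $F\subset\Lambda$ with all degrees even. The matrix $\tau^{1/2}h_\Lambda\tau^{1/2}$ is the matrix ${\rm K}$ of Ref. [17]. Theorems 1.1 and 1.2 of that paper state that $|\det{\rm K}|=Z^2>0$ and, for orientations $a,b$ of distinct edges $x,y$, that
$$|(h_\Lambda^{-1})_{ab}|=\frac{\tau_x\tau_y}Z\Big|\sum_Fe^{-i\,{\rm wind}(F)/2}\,\tau(F)\Big|. \tag{20}$$
Let $v_a,v_b$ be the heads of $a,b$. The sum runs over those $F\subset\Lambda\setminus\{x,y\}$ that have even degree at every vertex once the half-edges from $x$ to $v_a$ and from $y$ to $v_b$ are added. Resolving the vertices without crossings splits this graph into disjoint loops and a path from $x$ to $y$. The total turning angle of the path is ${\rm wind}(F)$.

*The phase.* Fix a smooth simple arc $\gamma$ from $y$ to $x$ that continues the two half-edges smoothly, avoids the vertices, and crosses edges transversally. The path and $\gamma$ form a closed curve. By Whitney's theorem [27], its rotation number and its number of double points have opposite parity. The double points are the crossings of $\gamma$ with the path.

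Each loop of $F$ misses the path and crosses the closed curve an even number of times. It therefore crosses $\gamma$ an even number of times. Hence
$$e^{-i\,{\rm wind}(F)/2}={\rm const}\cdot(-1)^{\#(\gamma\cap F)}, \tag{21}$$
with a constant independent of $F$.

*The clusters.* As in the even-subgraph representation of Grimmett and Janson [26], let
$$q(\omega)=\prod_{z\in\omega}\tau_z\prod_{z\in\Lambda\setminus\omega}(1-\tau_z),$$
so that $\tau(F)=\sum_{\omega\supset F}q(\omega)$. If $\Lambda$ has $V$ vertices, $\omega$ has $n(\omega)=2^{|\omega|-V+k(\omega)}$ even subgraphs. Thus $Z=\sum_\omega q(\omega)n(\omega)$, and $q(\omega)n(\omega)/Z=\phi^0_\Lambda(\omega)$. Similarly,
$$\tau_x\tau_y\,\tau(F)=\frac1{(M_x-1)(M_y-1)}\sum_{\omega\supset F,\ x,y\notin\omega}q(\omega).$$

Insert this into Eq. (20) and sum first over $F\subset\omega$. Admissible $F$ exist only if $v_a\leftrightarrow v_b$ in $\omega$, and then there are $n(\omega)$ of them. Suppose that $\omega$ contains a circuit separating $x$ from $y$. Adding it to $F$ modulo $2$ reverses the sign (21), so the sum over $F$ vanishes. Therefore
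$$|(h_\Lambda^{-1})_{ab}|\le\frac{\phi^0_\Lambda\big(x,y\text{ closed},\ v_a\leftrightarrow v_b,\ \text{no open circuit separates }x\text{ from }y\big)}{(M_x-1)(M_y-1)}.$$

In particular, the off-diagonal blocks are bounded. The $(x,x)$ block of the equation $h_\Lambda h_\Lambda^{-1}=1$ then bounds the diagonal blocks.

On the event above, an open path joins $v_a$ to $v_b$. Moreover, a dual path joins a face adjacent to $x$ to a face adjacent to $y$, where edges outside $\Lambda$ count as closed. Both paths reach distance $R$ when $R\le|x-y|-2$. Comparison with the wired measure, on the lattice and on its dual, gives Eq. (7). ∎

## Appendix C: Influence inequality with quenched disorder

We use the following theorem [20]. Let $\mathcal A\subset[0,1]^d$ be monotone in each coordinate and have Lebesgue measure $p\in(0,1)$. Let ${\rm Inf}_i$ be the probability that $1_{\mathcal A}$ is not almost everywhere constant on a random line in direction $i$. Then, with an absolute constant $c$,
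$$\sum_i{\rm Inf}_i\ge c\,p(1-p)\log\frac1{2\max_i{\rm Inf}_i}. \tag{22}$$

We extend the coding of Graham and Grimmett [21] to include the disorder. Order the edges of the torus, and attach two independent uniform variables $\zeta_x,\zeta_x'$ to each. Let $u_x$ be the $\zeta_x$-quantile of its law. Successively put $\omega_x=1$ if
$$\zeta_x'>1-\phi_t(\omega_x=1\mid\omega_{<x}),$$
and $\omega_x=0$ otherwise. Then $\omega$ has law $P_t$. By Sect. 2.2 and induction, $\omega$ is increasing in all $\zeta'_x$ and decreasing in all $\zeta_x$. A decreasing event $A$ thus becomes a monotone set $\mathcal A$.

Since the $u_x+t$ are bounded, the variance of $\omega_x$ given any other edges is bounded below. Comparing $\zeta_x'=0$ with $\zeta_x'=1$ gives
$$\begin{aligned}{\rm Inf}(\zeta_x')&\le\big\langle\phi_t\big[\phi_t(A\mid\omega_{<x},\omega_x=0)-\phi_t(A\mid\omega_{<x},\omega_x=1)\big]\big\rangle\\&\le-C\big\langle\phi_t\big[{\rm Cov}_{\phi_t}(1_A,\omega_x\mid\omega_{<x})\big]\big\rangle\le CI_x(A).\end{aligned}$$
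The last step is the law of total covariance. The omitted term is the covariance of the decreasing function $\phi_t(A\mid\omega_{<x})$ with the increasing function $\phi_t(\omega_x\mid\omega_{<x})$, which is nonpositive by FKG.

For $\zeta_x$, note that $\phi_t(A)$ is a convex combination of $\phi_t(A\mid\omega_x=0)$ and $\phi_t(A\mid\omega_x=1)$. Neither of these depends on $u_x$. Comparing the two extreme values of $u_x$ gives
$${\rm Inf}(\zeta_x)\le\big\langle\phi_t(A\mid\omega_x=0)-\phi_t(A\mid\omega_x=1)\big\rangle\le CI_x(A).$$
Inserting both bounds into Eq. (22) proves Eq. (9). ∎
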